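\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathsf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Fb}{\bar F}

\begin{document}
\title{Kingman's Exponential Bound for Queues with Any Number of Servers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kingman's exponential bound controls the waiting-time tail of a single-server queue with the exact exponent and with prefactor one. In this paper, the bound is extended to first-come-first-served queues with any number $k$ of servers. For Poisson arrivals, and more generally for interarrival times $A$ that are new worse than used, it is proved that $\Pr(W>x)\le e^{-k\theta x}$ whenever the service time $S$ satisfies $\E[e^{\theta(S-kA)}]\le1$. Neither the exponent nor the prefactor can be improved. The proof dominates the vector of server workloads by a common level plus independent overshoots. For arbitrary renewal arrivals with finite variance and light-tailed service, the queue length is shown to have an exponential tail on the scale $1/(1-\rho)$, uniformly in $k$, where $\rho$ is the load. The method is then extended to heavy-tailed service. For Poisson arrivals, it yields the sharp heavy-traffic constant of every waiting-time moment of order $p\ge1$, uniformly in $k$, when $p+1$ service moments are finite. In particular, the conjectured multi-server form of Kingman's mean bound holds to leading order for every $M/G/k$ queue with finite service variance.
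\end{abstract}

\section{Introduction}
Call centers, computing clusters and banks of communication channels are dimensioned so that long delays are rare. With one server, this requirement is easy to check. Kingman's bound \cite{K64} states that $\Pr(W>x)\le e^{-\theta x}$ for every $\theta>0$ such that $\E[e^{\theta(S-A)}]\le 1$, where $W$, $S$ and $A$ are the waiting, service and interarrival times. It holds at every load and threshold. With several servers, the waiting time is no longer a reflected random walk, and the available bounds lose the exponent, the prefactor or both.

This paper asks whether a queue with $k$ servers obeys the bound of a single server that works $k$ times as fast. The answer is shown to be yes for Poisson arrivals, for every $k$ and every service distribution. The consequences for other arrival processes and for heavy-tailed service are then derived.

\subsection{Prior Work and Motivation}
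For a fixed number of servers, the asymptotic behavior of the queue is well understood. The scaled waiting time is exponential in heavy traffic \cite{Kol74}. Under regularity conditions, the tail has the same exponent as that of the fast single server \cite{NT81,SS95}. These limits do not control the dependence on $k$. A bound valid at every threshold is available if customers are assigned to servers cyclically \cite{K70}, but in heavy traffic this multiplies the contribution of the service variance by $k$.

Bounds that are uniform in $k$ are more recent. Let $Q$ be the number of waiting customers, and let $c_A$ and $c_S$ be the coefficients of variation of $A$ and $S$. In the Halfin--Whitt regime $\rho=1-B/\sqrt k$, Gamarnik and Goldberg \cite{GG13} bound the limiting tail of $Q/\sqrt k$ by $\exp(-2Bx/(c_A^2+c_S^2)+o(x))$. Li and Goldberg \cite{LG25} obtain the first explicit general bounds on the scale $1/(1-\rho)$ for all $k$ and $\rho$. With $m>2$ service moments, their bound on $\Pr((1-\rho)Q\ge x)$ decays as $x^{-m/2}$ and has a prefactor above $10^{19}$. For light tails, it improves to $O(\exp(-x^\alpha))$ with $\alpha<1$. They leave open the precise relation between moment assumptions, tail decay and scaling in $1/(1-\rho)$.

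For the mean, the single-server bound
\begin{equation}\label{eq:daley}
\E[Q]\le\frac{c_A^2+c_S^2}{2(1-\rho)}
\end{equation}
has been conjectured to extend to $k$ servers, in particular for Poisson arrivals \cite{D97,LG25}. For such arrivals and $\E[S]=1$, Hong \cite{H25} proves $\E[Q]\le R_{\max}/(1-\rho)$, where $R_{\max}$ is the supremum of the mean residual service time. A refinement in \cite{H25} recovers the constant in \eqref{eq:daley} when $k(1-\rho)\to0$. The works \cite{GG13,LG25,H25} rest on a modified queue in which a server that would be idle starts an artificial job distributed as $S$.

The present approach resembles Huang's analysis of energy-harvesting transmitters \cite{Huang13}. A battery that is drained only when it holds enough energy is not a random walk. It is nevertheless dominated by a reflected random walk plus an overshoot, and Kingman's bound applies to the first term. A multi-server queue has the same feature, since it drains at full speed only when it holds enough customers. In \cite{Huang13}, the two terms are bounded separately, which halves the exponent. Here there are $k-1$ overshoots, and their distribution is chosen so that nothing is lost.

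Several other ingredients are known. Comparison with a distribution that decreases under one step of a monotone chain is classical \cite{K70,MS02}. Products of exponentially tilted residual lives appear in the tail asymptotics of \cite{NT81,SS95}. The observation made here is that such a product, restricted to nonnegative workloads, is a valid comparison distribution.

\subsection{Contributions and Organization}
Time is scaled so that $\E[S]=1$. The arrival rate is $\lambda$, the load is $\rho=\lambda/k<1$, and $r=\E[S^2]/2=(1+c_S^2)/2$. The following results are obtained.
\begin{enumerate}
\item Let $A$ be exponential or, more generally, new worse than used. If $\E[e^{\theta(S-kA)}]\le1$, then
\[
\Pr(W>x)\le e^{-k\theta x}\qquad\text{for all }x\ge0\text{ and all }k.
\]
The exponent and the prefactor are both optimal.
\item For Poisson arrivals, $\E[Q]\le\rho^2r/(1-\rho)+\rho R_{\max}$. The first term is the exact single-server mean, and the second does not grow with $k$.
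\item For all renewal arrivals with $c_A<\infty$ and all light-tailed service times, $\Pr((1-\rho)Q>x)\le3e^{-x/C}$, with an explicit $C$ that depends on neither $k$ nor $\rho$.
\item For Poisson arrivals, $p\ge1$ and $\E[S^{p+1}]<\infty$,
\[
\lim_{\rho\uparrow1}\ \sup_{k\ge1}\ (1-\rho)^p\,\E[(kW)^p]=\Gamma(p+1)\,r^p.
\]
The case $p=1$ gives \eqref{eq:daley} up to a factor $1+o(1)$ that is uniform in $k$.
\end{enumerate}
For Poisson arrivals, inequality \eqref{eq:daley} is also proved at every load for several classes of service distributions. It is not proved at every load for all of them.

Section~\ref{sec:model} describes the queue. Tail bounds are derived in Section~\ref{sec:tail} and moment bounds in Section~\ref{sec:mom}. Section~\ref{sec:num} evaluates some examples, and Section~\ref{sec:con} concludes. The lemmas are proved in the appendices.

\section{Model and Metric}\label{sec:model}
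\subsection{Queueing Model}
Customers are served in order of arrival by $k$ identical servers. The interarrival times $\{A_n\}$ and the service times $\{S_n\}$ are independent i.i.d.\ sequences of nonnegative random variables, with $\E[A]=1/\lambda$ and $\E[S]=1$. Write
\[
\Fb(u)=\Pr(S>u),\qquad \psi(\theta)=\int_0^\infty e^{\theta u}\Fb(u)\,du=\frac{\E[e^{\theta S}]-1}{\theta}.
\]
For $w\in\R^k$, let $J_sw$ be obtained by adding $s$ to a smallest coordinate of $w$. Let $\one$ be the all-one vector and $w^+$ the coordinatewise positive part. The server workloads seen by successive customers follow the Kiefer--Wolfowitz recursion \cite{KW55}
\begin{equation}\label{eq:KW}
w^{(n+1)}=(J_{S_n}w^{(n)}-A_n\one)^+,\qquad w^{(1)}=0.
\end{equation}
Customer $n$ waits for the time $W_n=\min_i w^{(n)}_i$.

Let $\cH$ be the class of symmetric, coordinatewise nondecreasing, Lipschitz functions on $\R^k$, and define
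\[
\cP h(w)=\E\big[h((J_Sw-A\one)^+)\big].
\]
Sorting a vector, adding a fixed vector and taking positive parts are all monotone and nonexpansive in the maximum norm. Hence $\cP$ maps $\cH$ into itself. The same monotonicity shows that no customer starts earlier if service times are increased, if extra customers are inserted, or if arrivals are postponed without changing their order.

The following assumption is used in Section~\ref{sec:nwu}.
\begin{assumption}\label{as:nwu}
The interarrival time is \emph{new worse than used}: $\Pr(A>t+u)\ge\Pr(A>t)\Pr(A>u)$ for all $t,u\ge0$.
\end{assumption}
It holds for Poisson arrivals and for every distribution with decreasing failure rate, such as a mixture of exponentials.

\subsection{Performance Metric}
The variables $W_n$ increase stochastically to the steady-state waiting time $W$ \cite{KW55}. Let $Q(t)$ be the number of waiting customers at time $t$ when the system starts empty and the arrival process is time-stationary. Then $Q(t)$ increases stochastically to the steady-state queue length $Q$. At least $j$ customers are waiting exactly when the $j$-th most recent arrival has not started service. This gives the distributional form of Little's law \cite{HN71},
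\begin{equation}\label{eq:little}
\Pr(Q\ge j)=\Pr(W>A_e+A_1+\dots+A_{j-1}),\qquad j\ge1.
\end{equation}
Here the variables on the right are independent, and $A_e$ has density $\lambda\Pr(A>u)$. For Poisson arrivals, $Q$ is therefore mixed Poisson with parameter $\lambda W$, and $\E[Q]=\rho\,\E[kW]$.

\section{Tail Probability}\label{sec:tail}
\subsection{Poisson and Burstier Arrivals}\label{sec:nwu}
Fix $\theta>0$ such that $z=\E[e^{\theta S}]$ is finite. Let the \emph{overshoots} $R_1,\dots,R_k$ be i.i.d.\ with tail
\begin{equation}\label{eq:G}
G(y)=\Pr(R_1>y)=\frac{\E[e^{\theta(S-y)}-1;\,S>y]}{z-1},\qquad y\ge0.
\end{equation}
Let the \emph{level} $X$ be an independent exponential variable with rate $k\theta$. The workload vector will be dominated by
\[
V=(X,\ X+R_2,\ \dots,\ X+R_k).
\]
The effect on $V$ of one more customer, with an independent service time $S$, can be computed exactly.

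\begin{lemma}\label{lem:balance}
For every $g\in\cH$,
\[
\E[g(J_SV)]=z\,\E[g(V)]-(z-1)\,\E[g(R_1,\dots,R_k)].
\]
\end{lemma}
Lemma~\ref{lem:balance} is proved in Appendix~\ref{app:balance}. It leads to the main result of the paper.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{as:nwu} hold, and let $\theta>0$ satisfy
\begin{equation}\label{eq:cramer}
\E[e^{\theta(S-kA)}]\le1.
\end{equation}
Then, for every $k\ge1$, $x\ge0$ and integer $j\ge1$,
\begin{equation}\label{eq:main}
\Pr(W>x)\le e^{-k\theta x},\qquad \Pr(Q\ge j)\le\big(\E[e^{-k\theta A}]\big)^j\le z^{-j}.
\end{equation}
For Poisson arrivals, \eqref{eq:cramer} reads $\rho\psi(\theta)\le1$, and $\Pr(Q\ge j)\le(1+\theta/\rho)^{-j}$.
\end{theorem}
\begin{proof}
First, it is shown that
\begin{equation}\label{eq:super}
\E[\cP h(V)]\le\E[h(V)],\qquad h\in\cH.
\end{equation}
Put $\tilde h(w)=h(w^+)$, which belongs to $\cH$, and define the nondecreasing Lipschitz function
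\[
b(x)=\E[\tilde h(x,x+R_2,\dots,x+R_k)],\qquad x\in\R.
\]
Since $V\ge0$, we have $\E[h(V)]=\E[b(X)]$. Condition on $A$ and apply Lemma~\ref{lem:balance} to $g(w)=\tilde h(w-A\one)$. Replacing $R_1$ by zero can only decrease the subtracted term. Hence
\[
\E[\cP h(V)]\le z\,\E[b(X-A)]-(z-1)\,\E[b(-A)].
\]
It follows that $\E[\cP h(V)]-\E[h(V)]\le\int_{\R}b'(x)d(x)\,dx$, where
\[
d(x)=z\Pr(X-A>x)-(z-1)\Pr(-A>x)-\Pr(X>x).
\]
For $x\ge0$, condition \eqref{eq:cramer} gives
\[
d(x)=e^{-k\theta x}\big(z\,\E[e^{-k\theta A}]-1\big)\le0.
\]
If $t>0$ is not an atom of $A$, then
\begin{align*}
d(-t)&=z\,\E[e^{-k\theta(A-t)};A>t]-\Pr(A>t)\\
&\le\Pr(A>t)\big(z\,\E[e^{-k\theta A}]-1\big)\le0.
\end{align*}
The first inequality holds because, by Assumption~\ref{as:nwu}, $A-t$ given $A>t$ is stochastically larger than $A$. Since $b'\ge0$, this proves \eqref{eq:super}.

Next, $\cP^nh\in\cH$ for every $n$. Using $V\ge0$ and iterating \eqref{eq:super},
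\[
\E[h(w^{(n+1)})]=\cP^nh(0)\le\E[\cP^nh(V)]\le\E[h(V)].
\]
Take $h(w)=\varphi(\min_iw_i)$ with $\varphi$ nondecreasing and Lipschitz. The smallest coordinate of $V$ is $X$. Thus every $W_n$, and hence $W$, is stochastically smaller than $X$.

Last, Assumption~\ref{as:nwu} gives
\[
\Pr(A_e>u)=\lambda\int_0^\infty\Pr(A>u+t)\,dt\ge\Pr(A>u),
\]
so $\E[e^{-k\theta A_e}]\le\E[e^{-k\theta A}]$. The bound on $Q$ now follows from \eqref{eq:little}. For Poisson arrivals, $\E[e^{-k\theta A}]=(1+\theta/\rho)^{-1}$ and $z=1+\theta\psi(\theta)$.
\end{proof}

The distribution of $kA=\lambda A/\rho$ is determined by $\rho$ and the normalized interarrival time. Hence the bound on $Q$ does not depend on $k$. The next result shows that the best exponent in Theorem~\ref{thm:main} cannot be increased for any $k$, even if a larger prefactor is allowed.

\begin{proposition}\label{prop:opt}
If $\theta>0$ and $\E[e^{\theta(S-kA)}]>1$, then $\E[e^{k\theta W}]=\infty$.
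\end{proposition}
\begin{proof}
Choose $\ell$ such that $\E[e^{\theta(\min(S,\ell)-kA)}]>1$. Truncating the service times at $\ell$ decreases $W$. After truncation, any two coordinates in \eqref{eq:KW} differ by at most $\ell$. Summing over the coordinates gives
\[
kW_{n+1}+k\ell\ge\sum_iw^{(n+1)}_i\ge\sum_{m=1}^n\big(\min(S_m,\ell)-kA_m\big).
\]
Therefore $\E[e^{k\theta W_{n+1}}]\to\infty$.
\end{proof}

\begin{remark}
The prefactor is also optimal for every $k$. The mean number of idle servers is $k(1-\rho)$. For Poisson arrivals it follows that $\Pr(W>0)\ge1-k(1-\rho)$, which tends to one as $\rho\uparrow1$.
\end{remark}

\begin{remark}
Suppose that Assumption~\ref{as:nwu} holds, $c_A<\infty$, and $S$ has an exponential moment. By Taylor expansion, the largest $\theta$ satisfying \eqref{eq:cramer} is asymptotic to $2(1-\rho)/(c_A^2+c_S^2)$ as $\rho\uparrow1$. For $\rho=1-B/\sqrt k$, Theorem~\ref{thm:main} gives
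\[
\limsup_{k\to\infty}\Pr(Q>x\sqrt k)\le\exp\Big(-\frac{2Bx}{c_A^2+c_S^2}\Big).
\]
For these queues, the term $o(x)$ in the upper bound of \cite{GG13} can be deleted.
\end{remark}

\begin{corollary}\label{cor:mean}
Let arrivals be Poisson, and suppose that $\E[(S-u)^+]\le R_{\max}\Fb(u)$ for all $u\ge0$. Then, for every $k$,
\begin{equation}\label{eq:mean}
\E[Q]\le\frac{\rho^2r}{1-\rho}+\rho R_{\max}.
\end{equation}
In particular, \eqref{eq:daley} holds at every load if $R_{\max}\le1+c_S^2$.
\end{corollary}
\begin{proof}
Put $\Fb_e(u)=\E[(S-u)^+]=\int_u^\infty\Fb$. The hypothesis implies $\Fb_e(u)\le e^{-u/R_{\max}}$ and $\int_u^\infty\Fb_e\le R_{\max}\Fb_e(u)$. For $\theta<1/R_{\max}$, the integral $\chi=\int_0^\infty e^{\theta u}\Fb_e(u)\,du$ is thus finite. Integration by parts gives $\psi(\theta)=1+\theta\chi$ and $\chi\le r+\theta R_{\max}\chi$. Consequently,
\[
\psi(\theta)\le1+\frac{r}{1/\theta-R_{\max}}.
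\]
The choice $1/\theta=R_{\max}+\rho r/(1-\rho)$ satisfies $\rho\psi(\theta)\le1$. Theorem~\ref{thm:main} then gives $\E[Q]\le\rho/\theta$, which is \eqref{eq:mean}. If $R_{\max}\le2r$, then $\rho R_{\max}\le(1+\rho)r$, and the right side of \eqref{eq:mean} is at most $r/(1-\rho)$.
\end{proof}

\begin{remark}
Since $r\le R_{\max}$, the bound \eqref{eq:mean} is always below the bound $R_{\max}/(1-\rho)$ of \cite{H25}. The condition $R_{\max}\le1+c_S^2$ covers all gamma distributions and all distributions with increasing failure rate.
\end{remark}

\subsection{General Renewal Arrivals}
Some condition on the arrivals is needed in Theorem~\ref{thm:main}. To see this, drop the normalization of $S$, let $A=1$, and let $S$ equal $k+\frac12$ with probability $\frac15$ and $k-\frac12$ otherwise. Then \eqref{eq:cramer} holds with $e^{\theta/2}=4$. If $S_{n-k}=k+\frac12$, none of the $k$ predecessors of customer $n$ leaves earlier than half a time unit after customer $n$ arrives. Thus $\Pr(W\ge\frac12)\ge\frac15$, whereas $e^{-k\theta/2}=4^{-k}$.

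A uniform exponential tail still holds, with a smaller exponent. It is obtained by passing the arrivals through a gate that opens at Poisson times. The arrival and service fluctuations are then treated separately, as is also done in \cite{LG25}.

\begin{lemma}\label{lem:gate}
Let $c_A<\infty$. For each $t$, there is a coupling in which $Q(t)\le Q_1+Q_2$, where
\[
\Pr(Q_1>y)\le2\exp\Big(-\frac{(1-\rho)y}{2(1+c_A^2)}\Big),\qquad y\ge0,
\]
and $Q_2$ is stochastically smaller than the steady-state length of the $M/G/k$ queue with service time $S$ and load $\rho_2=2\rho/(1+\rho)$.
\end{lemma}
The proof is in Appendix~\ref{app:gate}. If $S$ has an exponential moment, there is a $\gamma>0$ with $\psi(1/\gamma)\le2$. This number depends only on the service distribution.

\begin{theorem}\label{thm:GI}
Let $c_A<\infty$ and $\psi(1/\gamma)\le2$. For every $k$, $\rho<1$ and $x\ge0$,
\[
\Pr\big((1-\rho)Q>x\big)\le3\exp\Big(-\frac{x}{2+2c_A^2+3\gamma}\Big).
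\]
\end{theorem}
\begin{proof}
The function $\Fb$ is a probability density with mean $r\ge\frac12$. Jensen's inequality gives $e^{r/\gamma}\le2$, so $\gamma\ge\frac12$. Put $v=(1-\rho)/(2\gamma)\le1$ and $\theta=\rho_2v\le1/\gamma$. By the convexity of $\psi$,
\[
\psi(\theta)\le1+\gamma\theta\le1+\frac{1-\rho}{2}\le2-\rho_2\le\frac1{\rho_2}.
\]
Theorem~\ref{thm:main} and the inequality $\ln(1+v)\ge2v/3$ yield
\[
\Pr(Q_2>y)\le(1+v)^{-y}\le e^{-(1-\rho)y/(3\gamma)}.
\]
Divide the threshold $x/(1-\rho)$ between $Q_1$ and $Q_2$ in the ratio $2(1+c_A^2):3\gamma$. The union bound proves the claim for $Q(t)$, and hence for $Q$.
\end{proof}

\section{Waiting-Time Moments}\label{sec:mom}
If $S$ has no exponential moment, \eqref{eq:cramer} has no positive solution. In this section, the exponential level is replaced by a level with a log-convex density. A related replacement is used for ruin probabilities in \cite{W94}. Arrivals are Poisson except in Corollary~\ref{cor:GI}.

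\subsection{Comparison with a Single Server}
A probability density $q$ on $[0,\infty)$ is called \emph{admissible} if it has a finite mean and satisfies two conditions. First, $q(s)=q(0)\exp(-\int_0^s\vartheta)$ for a continuous nonincreasing function $\vartheta:[0,\infty)\to[0,\infty)$. Second,
\begin{equation}\label{eq:adm}
\rho\int_0^sq(s-u)\Fb(u)\,du\le q(s),\qquad s\ge0.
\end{equation}
Condition \eqref{eq:adm} is a renewal inequality for a single server and does not involve $k$.

The overshoots must now grow with the level, and monotonicity of the test functions is no longer enough. Let $\cH_2$ consist of those $h\in\cH$ for which
\[
h(w_1',w_2,\dots,w_k)-h(w_1,w_2,\dots,w_k)
\]
is nondecreasing in $w_2,\dots,w_k$ whenever $w_1'\ge w_1$.

\begin{lemma}\label{lem:supermod}
Let $\varphi$ be nondecreasing, convex and Lipschitz. Let $h_N(w)$ be the expectation of $\sum_{n=1}^N\varphi(kW_n)$ when \eqref{eq:KW} starts from $w^+$. Then $h_N\in\cH_2$.
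\end{lemma}

\begin{lemma}\label{lem:env}
Let $S$ be bounded, not necessarily with unit mean, and let $q$ be admissible with $\rho=\lambda/k$. There is an integrable random vector $V\ge0$ such that $k\min_iV_i$ has density $q$ and
\[
\E[\cP h(V)]\le\E[h(V)],\qquad h\in\cH_2.
\]
\end{lemma}
These lemmas are proved in Appendices~\ref{app:supermod} and~\ref{app:env}. Together they give the following comparison.

\begin{theorem}\label{thm:icx}
Let $q$ be admissible. For every $k$ and every nondecreasing convex $\varphi:[0,\infty)\to[0,\infty)$,
\[
\E[\varphi(kW)]\le\int_0^\infty\varphi(s)q(s)\,ds.
\]
\end{theorem}
\begin{proof}
It suffices to prove the bound for each $W_n$. By monotone convergence, $\varphi$ may be taken Lipschitz and $S$ may be truncated. Truncation with $\lambda$ fixed preserves \eqref{eq:adm}. For $w\ge0$,
\[
h_{N+1}(w)=\varphi(k\min\nolimits_iw_i)+\cP h_N(w).
\]
Lemmas~\ref{lem:supermod} and~\ref{lem:env} give $\E[h_{N+1}(V)]\le\int\varphi q+\E[h_N(V)]$. Therefore
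\[
\sum_{n=1}^N\E[\varphi(kW_n)]=h_N(0)\le\E[h_N(V)]\le N\int\varphi q.
\]
The terms on the left are nondecreasing in $n$, and $N$ is arbitrary. Hence each term is at most $\int\varphi q$.
\end{proof}

\begin{corollary}\label{cor:hyper}
If $S$ is a finite mixture of exponentials, then $\E[Q]\le\rho r/(1-\rho)$ for every $k$. In particular, \eqref{eq:daley} holds at every load.
\end{corollary}
\begin{proof}
Let $q=(1-\rho)\sum_{n\ge1}\rho^{n-1}\Fb^{*n}$. This density satisfies \eqref{eq:adm} and has mean $r/(1-\rho)$. Its Laplace transform is $(1-\rho)f/(1-\rho f)$, where $f(\xi)=\sum_ip_i/(\xi+\mu_i)$ is the transform of $\Fb$. The function $f$ decreases between its poles, and $f(0)=1$. Thus $\rho f=1$ has one negative root to the right of each pole, and every residue of the transform is positive. So $q$ is a finite mixture of exponentials, and hence log-convex and admissible. Apply Theorem~\ref{thm:icx} with $\varphi(s)=s$.
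\end{proof}

\subsection{General Service Times and Heavy Traffic}
For $\tau>0$, define
\[
\Delta(\tau)=1-\rho\,\tau\,\E[e^{S/\tau}-1;\,S\le\tau]-2e\rho\,\E[S;\,S>\tau].
\]
\begin{lemma}\label{lem:mix}
Let $\E[S^2]<\infty$ and $\Delta(\tau)>0$, and put $K=e\rho\tau/\Delta(\tau)$. The density proportional to
\[
q_0(s)=e^{-s/\tau}+K\,\E[e^{-s/S};\,S>\tau]
\]
is admissible.
\end{lemma}
Lemma~\ref{lem:mix} is proved in Appendix~\ref{app:mix}.

\begin{theorem}\label{thm:mom}
Let $p\ge1$ and $\E[S^{p+1}]<\infty$. If $\Delta(\tau)>0$, then for every $k$,
\begin{equation}\label{eq:mom}
\E[(kW)^p]\le\Gamma(p+1)\Big(\tau^p+\frac{e\rho\,\E[S^{p+1};S>\tau]}{\Delta(\tau)}\Big).
\end{equation}
Moreover, with the service distribution fixed,
\begin{equation}\label{eq:limit}
\lim_{\rho\uparrow1}\ \sup_{k\ge1}\ (1-\rho)^p\,\E[(kW)^p]=\Gamma(p+1)\,r^p.
\end{equation}
\end{theorem}
\begin{proof}
We have $\int q_0\ge\tau$ and
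\[
\int_0^\infty s^pq_0(s)\,ds=\Gamma(p+1)\big(\tau^{p+1}+K\,\E[S^{p+1};S>\tau]\big).
\]
Thus \eqref{eq:mom} follows from Theorem~\ref{thm:icx} and Lemma~\ref{lem:mix}.

Next, $(e^x-1-x)/x^2$ is below one on $(0,1]$ and tends to $\frac12$ at zero. Also, $\E[S;S>\tau]\le\E[S^2;S>\tau]/\tau$. These facts and dominated convergence give
\begin{equation}\label{eq:Delta}
\Delta(\tau)\ge1-\rho-\frac{2e\,\E[S^2]}{\tau}
\qquad\text{and}\qquad
\Delta(\tau)\ge1-\rho-\frac{r+o(1)}{\tau}\quad(\tau\to\infty).
\end{equation}
Fix $\eta>0$ and take $\tau=(1+\eta)r/(1-\rho)$. Then $\Delta(\tau)/(1-\rho)$ stays bounded away from zero as $\rho\uparrow1$, while $\E[S^{p+1};S>\tau]\to0$. By \eqref{eq:mom}, the upper limit in \eqref{eq:limit} is at most $\Gamma(p+1)(1+\eta)^pr^p$. Let $\eta\downarrow0$.

Last, take $k=1$. As $\rho\uparrow1$, $(1-\rho)W$ converges in distribution to an exponential variable with mean $r$ \cite{Kol74}. Fatou's lemma gives the matching lower limit.
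\end{proof}

\begin{remark}
For $p=1$, Theorem~\ref{thm:mom} states that
\[
\sup_{k\ge1}\E[Q]=\frac{1+c_S^2+o(1)}{2(1-\rho)}\qquad(\rho\uparrow1)
\]
for every service distribution with finite variance. Kingman's constant is therefore an asymptotic upper bound however fast $k$ grows.
\end{remark}

\begin{corollary}\label{cor:GI}
Consider arbitrary renewal arrivals with $c_A<\infty$. If $p\ge1$ and $\E[S^{p+1}]<\infty$, then $\E[Q^p]\le C(1-\rho)^{-p}$ for all $k$ and $\rho$. The constant $C$ depends only on $p$, $c_A$ and $\E[S^{p+1}]$.
\end{corollary}
\begin{proof}
Use Lemma~\ref{lem:gate}. The required bound on $\E[Q_1^p]$ follows from its tail. For $Q_2$, apply \eqref{eq:mom} at load $\rho_2$ with $\tau=11\,\E[S^2]/(1-\rho_2)$. By \eqref{eq:Delta}, $\Delta(\tau)\ge(1-\rho_2)/2$, and $1-\rho_2\ge(1-\rho)/2$. The $p$-th moment of a Poisson variable with mean $x$ is at most $C_p(1+x^p)$. Hence \eqref{eq:little} gives the required bound on $\E[Q_2^p]$. Let $t\to\infty$.
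\end{proof}

\begin{remark}
The moment condition cannot be weakened, since it is necessary for $k=1$ \cite{KW56}. Integrating the tail bound of \cite{LG25} requires more than $2p$ service moments.
\end{remark}

\section{Numerical Results}\label{sec:num}
Table~\ref{tab} compares bounds on $\E[Q]$ for Poisson arrivals, gamma service times and $\rho=0.9$. The entries are evaluated from the formulas, with $\theta$ solving $\rho\psi(\theta)=1$. The bound $\rho/\theta$ of Theorem~\ref{thm:main} holds for all $k$. In these examples it exceeds the exact single-server value by less than $13\%$, and it lies below the conjectured bound \eqref{eq:daley}.

\begin{table}[h]
\centering
\caption{Mean queue length at load $0.9$}\label{tab}
\begin{tabular}{cccccc}
\hline
Gamma shape & $\theta$ & Exact, $k=1$ & $\rho/\theta$ & Bound \eqref{eq:daley} & $R_{\max}/(1-\rho)$ \cite{H25}\\
\hline
$2$ & $0.1349$ & $6.08$ & $6.67$ & $7.5$ & $10$\\
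$1$ & $0.1000$ & $8.10$ & $9.00$ & $10$ & $10$\\
$1/2$ & $0.0659$ & $12.15$ & $13.66$ & $15$ & $20$\\
\hline
\end{tabular}
\end{table}

\section{Conclusion}\label{sec:con}
Kingman's exponential bound has been shown to hold, with its exponent and prefactor unchanged, for any number of servers when interarrival times are new worse than used. For general renewal arrivals, it gives an exponential tail on the scale $1/(1-\rho)$. A log-convex version of the comparison gives the sharp heavy-traffic moment constants for Poisson arrivals, uniformly in the number of servers.

Two questions are not answered here. The first is whether \eqref{eq:daley} holds for $M/G/k$ at every load and for every service distribution. This would follow if log-convexity could be dropped from Theorem~\ref{thm:icx}. The second is to find the best uniform exponent when Assumption~\ref{as:nwu} fails.

\appendices
\section{Proof of Lemma~\ref{lem:balance}}\label{app:balance}
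Convolution with a smooth, compactly supported, permutation-symmetric density preserves $\cH$ and approximates $g$ uniformly. So $g$ may be assumed smooth with bounded gradient. Define
\begin{align*}
a(x)&=\E[g(x+R_1,x+R_2,\dots,x+R_k)],\\
b(x)&=\E[g(x,x+R_2,\dots,x+R_k)],\\
c(x)&=\E[g(x+S,x+R_2,\dots,x+R_k)],\\
\alpha_x(y)&=\E[\partial_1g(x+y,x+R_2,\dots,x+R_k)].
\end{align*}
Then $a-b=\int_0^\infty G\alpha_x$ and $c-b=\int_0^\infty\Fb\alpha_x$. By \eqref{eq:G}, $G(0)=1$ and $R_1$ has density
\[
-G'=\theta G+\frac{\theta}{z-1}\Fb.
\]
Since $g$ is symmetric,
\[
a'(x)=k\,\E[\alpha_x(R_1)]=k\theta\Big(a(x)-b(x)+\frac{c(x)-b(x)}{z-1}\Big).
\]
Equivalently, $c=zb+(z-1)\big(a'/(k\theta)-a\big)$. Moreover,
\[
\E\Big[\frac{a'(X)}{k\theta}-a(X)\Big]=\int_0^\infty\big(e^{-k\theta x}a(x)\big)'\,dx=-a(0).
\]
Hence $\E[c(X)]=z\,\E[b(X)]-(z-1)a(0)$, which is the stated identity.\hfill$\blacksquare$

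\section{Proof of Lemma~\ref{lem:gate}}\label{app:gate}
Put $\rho_1=(1+\rho)/2$. Place a gate in front of the queue, and open it at the points of an independent Poisson process of rate $\lambda/\rho_1$. At each opening, the oldest customer at the gate passes. If there is none, a dummy customer with an independent service time passes.

The system behind the gate is an initially empty $M/G/k$ queue with load $\rho/\rho_1=\rho_2$. The gate only postpones arrivals and inserts customers, so no real customer starts earlier than in the original system. Thus $Q(t)\le Q_1+Q_2$, where $Q_1$ and $Q_2$ count the customers waiting at the gate and behind it at time $t$.

The number $Q_1$ is the largest excess of arrivals over openings in an interval ending at $t$. Look backward from $t$, and let $\Pi_i$ count the openings in the $i$-th complete interarrival interval of the stationary arrival process. The $\Pi_i$ are i.i.d., and
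\[
Q_1\le1+\sup_{n\ge0}\sum_{i=1}^n(1-\Pi_i).
\]
Let $\delta=(1-\rho)/(2(1+c_A^2))\le\frac12$. Since $\delta\le2\rho_1(1-\rho_1)/(1+c_A^2)$,
\[
\E[(1-\delta)^{\Pi_1}]=\E[e^{-\delta\lambda A/\rho_1}]
\le1-\frac{\delta}{\rho_1}+\frac{\delta^2(1+c_A^2)}{2\rho_1^2}\le1-\delta.
\]
Kingman's bound \cite{K64} therefore applies to this walk with exponent $-\ln(1-\delta)\ge\delta$. It gives $\Pr(Q_1>y)\le e^{-\delta(y-1)}\le2e^{-\delta y}$.\hfill$\blacksquare$

\section{Proof of Lemma~\ref{lem:supermod}}\label{app:supermod}
Since $\cP$ preserves $\cH$, we have $h_N\in\cH$. It remains to check the increments, for $k\ge2$ and $w\ge0$. This is done with a sample-path derivative, as in perturbation analysis \cite{Gl91}.

Condition on the arrival times $0=T_1\le\dots\le T_N$, and put $T_n=\infty$ for $n>N$.  Regard $w_i$ as the time at which server $i$ first becomes free. Each customer is assigned to the server that becomes free earliest, with ties broken against server~$1$.

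Let server~$1$ take its successive service times from an i.i.d.\ list $S_1',S_2',\dots$. Let the other servers, called the \emph{group}, share an independent list $S_1'',S_2'',\dots$. A customer's server is selected before its service time is read. Hence the customers' service times are still i.i.d.

Put $t_l=w_1+S_1'+\dots+S_{l-1}'$, and let $n_l$ be the $l$-th customer of server~$1$. A sufficiently small increase in $w_1$ leaves the assignment of the first $N$ customers unchanged. It delays the start of customer $n_l$ by the same amount if $T_{n_j}\le t_j$ for all $j\le l$, and it changes no other starting time. The right derivative of $\sum_{n\le N}\varphi(kW_n)$ with respect to $w_1$ is therefore
\begin{equation}\label{eq:ipa}
k\sum_{l:\ T_{n_j}\le t_j\ \forall j\le l}\varphi_+'\big(k(t_l-T_{n_l})\big).
\end{equation}

Up to and including the first $l$ with $T_{n_l}>t_l$, server~$1$ becomes free at the times $t_1,t_2,\dots$. So \eqref{eq:ipa} can be evaluated in an auxiliary system in which these are always its free times. In that system, let $u_m$ be the earliest free time in the group just before the group takes its $m$-th customer. Customers are allocated by merging the nondecreasing sequences $\{t_l\}$ and $\{u_m\}$. Thus
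\[
n_l=l+\#\{m:u_m\le t_l\},
\]
and the $m$-th customer of the group has index $i_m=m+\#\{l:t_l<u_m\}$. When this customer is taken, the smallest free time $u_m$ of the group is replaced by $\max(u_m,T_{i_m})+S_m''$.

This replacement is a nondecreasing function of $u_m$. By induction on $m$, the sorted free times of the group are nondecreasing in $w_2,\dots,w_k$. Hence every $n_l$, and so every $T_{n_l}$, is nonincreasing in these variables. Since $\varphi_+'$ is nonnegative and nondecreasing, \eqref{eq:ipa} is nondecreasing in $w_2,\dots,w_k$. The total cost is Lipschitz in $w_1$. Taking expectations and integrating from $w_1$ to $w_1'$ completes the proof.\hfill$\blacksquare$

\section{Proof of Lemma~\ref{lem:env}}\label{app:env}
First, the overshoot distributions are constructed. Let $S\le\ell$. For $s,t,y\ge0$, define
\[
\hat G_t(y)=\rho\int_0^t\frac{q(t-u)}{q(t)}\Fb(y+u)\,du,\qquad G_s(y)=\max_{0\le t\le s}\hat G_t(y).
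\]
By \eqref{eq:adm}, $0\le G_s(y)\le1$. The function $G_s(y)$ is nondecreasing in $s$, nonincreasing in $y$, and zero if $s=0$ or $y\ge\ell$. It is Lipschitz in $(s,y)$, because $\vartheta$ is bounded, only $u\le\ell$ contributes, and $\int_0^\infty|\Fb(y+u)-\Fb(y'+u)|\,du\le|y-y'|$.

For $\delta>0$, splitting the integral at $u=\delta$ gives
\[
\hat G_{t+\delta}(y)=\frac{q(t)}{q(t+\delta)}\hat G_t(y+\delta)+\rho\int_0^\delta\frac{q(t+\delta-u)}{q(t+\delta)}\Fb(y+u)\,du.
\]
Both ratios are nonincreasing in $t$, since $\vartheta$ is. Maximizing over $t\le s$ yields
\[
q(s+\delta)G_{s+\delta}(y)\ge q(s)G_s(y+\delta)+\rho\int_0^\delta q(s+\delta-u)\Fb(y+u)\,du.
\]
Subtract $q(s)G_s(y)$, divide by $\delta$ and let $\delta\downarrow0$. This gives
\begin{equation}\label{eq:pde}
\partial_sG_s-\partial_yG_s\ge\vartheta(s)G_s+\rho\Fb\qquad\text{almost everywhere.}
\end{equation}

Now draw $s$ from $q$ and put $x=s/k$. Given $s$, let $R_1,\dots,R_k$ be i.i.d.\ with tail $G_s$, possibly with an atom at zero. Define $V=(x,x+R_2,\dots,x+R_k)$.

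The class $\cH_2$ is preserved by the substitution $w\mapsto w^+$ and by the smoothing of Appendix~\ref{app:balance}. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\E[h(J_SV-A\one)]\le\E[h(V)]
\end{equation}
for smooth $h\in\cH_2$. Put $g(w)=\E[h(w-A\one)]$. Then $g\in\cH_2$ is continuously differentiable. Because $A$ is exponential,
\begin{equation}\label{eq:res}
\sum_{i=1}^k\partial_ig=\lambda(h-g).
\end{equation}

Conditionally on $s$, define $a(s)$, $b(s)$, $c(s)$ and $\alpha_s(y)$ from $g$ as in Appendix~\ref{app:balance}. Also define
\begin{align*}
H(s)&=\E[h(x,x+R_2,\dots,x+R_k)],\\
\beta_s(y)&=\E[\partial_1g(x+y,x,x+R_3,\dots,x+R_k)],
\end{align*}
with $\beta_s=0$ if $k=1$. Membership in $\cH_2$ gives $0\le\beta_s\le\alpha_s$. As before, $a-b=\int G_s\alpha_s$ and $c-b=\int\Fb\alpha_s$, with integrals over $y\ge0$.

The functions $a$ and $b$ are Lipschitz. To differentiate them, first change $x$ and then change the distributions of the $R_i$ one at a time. For almost every $s$, symmetry, dominated convergence and \eqref{eq:res} give
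\begin{align*}
a'&=\E[\alpha_s(R_1)]+k\int(\partial_sG_s)\,\alpha_s,\\
b'&=\rho(H-b)+(k-1)\int(\partial_sG_s)\,\beta_s.
\end{align*}
Dropping the atom at zero shows that $\E[\alpha_s(R_1)]\ge\int(-\partial_yG_s)\alpha_s$. Since $\partial_sG_s\ge0$ and $\beta_s\le\alpha_s$, it follows from \eqref{eq:pde} that
\begin{align*}
(a-b)'&\ge\int(\partial_sG_s-\partial_yG_s)\,\alpha_s-\rho(H-b)\\
&\ge\vartheta\,(a-b)+\rho(c-H).
\end{align*}
Equivalently, $\big(q\,(a-b)\big)'\ge\rho\,q\,(c-H)$. The function $q\,(a-b)$ vanishes at zero because $G_0=0$. It vanishes at infinity because $a-b$ is bounded. Integration gives $\int qc\le\int qH$, which is \eqref{eq:goal}.\hfill$\blacksquare$

\section{Proof of Lemma~\ref{lem:mix}}\label{app:mix}
Write $\varepsilon_v(s)=e^{-s/v}$ and $m_\tau=\E[S;S>\tau]$. Then $q_0=\int\varepsilon_v\,\mu(dv)$ for a finite measure $\mu$ on $[\tau,\infty)$ with
\[
\int v\,\mu(dv)=\tau+Km_\tau.
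\]
Thus $q_0$ is log-convex, and $-q_0'/q_0$ is continuous and lies in $[0,1/\tau]$. The mean is finite because $\E[S^2]<\infty$.

To verify \eqref{eq:adm}, fix $v\ge\tau$ and let $I_\sigma$ be the indicator of $[0,\sigma)$. If $\sigma\le\tau$, then
\[
I_\sigma*\varepsilon_v\le\varepsilon_v\int_0^\sigma e^{u/v}\,du\le\tau(e^{\sigma/\tau}-1)\,\varepsilon_v.
\]
If $\tau<\sigma\le v$, the first inequality gives $I_\sigma*\varepsilon_v\le e\sigma\varepsilon_v$. If $\sigma>v$, then
\[
(I_\sigma*\varepsilon_v)(s)\le v\,e^{-(s-\sigma)^+/v}\le e\,v\,\varepsilon_\sigma(s).
\]
Average over $\sigma=S$ and integrate against $\mu$. Since $\E[\varepsilon_S;S>\tau]\le q_0/K$,
\begin{align*}
\Fb*q_0&\le\big(\tau\,\E[e^{S/\tau}-1;S\le\tau]+em_\tau\big)q_0+e(\tau+Km_\tau)\,\E[\varepsilon_S;S>\tau]\\
&\le\Big(\tau\,\E[e^{S/\tau}-1;S\le\tau]+2em_\tau+\frac{e\tau}{K}\Big)q_0.
\end{align*}
By the definitions of $\Delta(\tau)$ and $K$, the last factor in parentheses equals $1/\rho$.\hfill$\blacksquare$

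\end{document}
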